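\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }
\setlist[enumerate]{topsep=2pt,itemsep=1pt,parsep=0pt}

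\title{Isolated Singularities of $k$-Hessian Equations\\
beyond the Serrin and Sobolev Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1\le k<n/2$. We determine all isolated singularities of nonpositive
$k$-admissible classical solutions of $F_k[u]=(-u)^p$ in the range
$nk/(n-2k)<p<k(n+1)/(n-1-2k)$, assuming neither symmetry nor a growth
bound. A nonremovable singularity is asymptotic to the explicit
homogeneous solution, except at the Sobolev exponent $k(n+2)/(n-2k)$,
where it is asymptotic to a single Fowler solution. The range cannot be
extended, because nonradial homogeneous solutions exist at its upper
endpoint. The main tool is a bound for the Hessian measure created by
reflecting the solution in a hyperplane, which forces blow-up limits to
be radial.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the behavior at the origin of nonpositive solutions of
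\begin{equation}\label{eq:main}
F_k[u]=(-u)^p\qquad\text{in }B_1\setminus\{0\}\subset\Rn,
\qquad 1\le k<\frac n2 .
\end{equation}
Three exponents play a role:
\[
p_s=\frac{nk}{n-2k},\qquad p_*=\frac{k(n+2)}{n-2k},\qquad
p^\sharp=\frac{k(n+1)}{n-1-2k},
\]
with $p^\sharp=\infty$ if $n=2k+1$. They are the Serrin exponent, the
Sobolev exponent, and the Sobolev exponent of dimension $n-1$. Ma and Zang
\cite{MZ} classified the singularities of \eqref{eq:main} for
$1<p\le p_s$. We do so for $p_s<p<p^\sharp$, and we show that the
classification breaks down at $p=p^\sharp$.

For $u\in C^2$, $F_k[u]=\sigma_k(D^2u)$ is the $k$-th elementary symmetric
function of the eigenvalues of the Hessian. Let $\Gamma_k$ be the convex
cone of symmetric matrices on which $\sigma_1,\dots,\sigma_k$ are
positive. An upper semicontinuous function $u\not\equiv-\infty$ is
\emph{$k$-convex}, written $u\in\Phi^k$, if every $C^2$ function touching
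it from above has Hessian in $\overline\Gamma_k$ at the contact point. For
such $u$, the symbol $F_k[u]$ stands for the Hessian measure of Trudinger
and Wang \cite{TW1,TW2}. As in \cite{MZ}, the singularity is
\emph{removable} if $u$ has a $k$-convex extension that is H\"older
continuous near the origin and satisfies the equation there in the sense
of measures.

When $k=1$, the function $-u$ solves the Lane--Emden equation. Its
singularities were described by Lions \cite{Li} for $p<p_s$, by Aviles
\cite{Av} for $p=p_s$, by Gidas and Spruck \cite{GS} for $p_s<p<p_*$, and
by Caffarelli, Gidas and Spruck \cite{CGS} for $p=p_*$; see also
\cite{KMPS}. Bidaut-V\'eron and V\'eron \cite{BV} reached
$p_*<p<p^\sharp$ under the additional hypothesis that $|x|^{2/(p-1)}u$ is
bounded, and they identified $p^\sharp$ as the threshold for nonradial
homogeneous solutions. For the $m$-Laplacian, the Sobolev exponent was
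recently treated by Yang \cite{Y}, and the range between the Serrin and
Sobolev exponents by Xu and Yang \cite{XY}.

For $k\ge2$, Dai, Fu, Gui and Qin \cite{DFGQ} proved the Liouville theorem
for $p<p_*$ and classified the entire solutions for $p=p_*$. From the
Liouville theorem, Ma and Zang \cite[Remark~4.2]{MZ} deduced the bound
$|u|\le C|x|^{-2k/(p-k)}$ for $p_s<p<p_*$. We are not aware of an earlier
asymptotic result for nonradial solutions with $k\ge2$ and $p>p_s$.

There are three obstacles. First, the equation has no Kelvin transform,
and singular solutions decay too slowly to start the method of moving
planes at infinity. The papers \cite{Y,XY} overcome this with Brock's
continuous Steiner symmetrization \cite{Br}, but we know of no analogue of
the underlying energy inequality for the Hessian integral. Second, purely
interior $C^2$ estimates fail for $k\ge3$. Third, for $p\ge p_*$ there are
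bounded entire solutions, so a Liouville theorem cannot supply an upper
bound for $u$.

To state the results, put
\begin{equation}\label{eq:constants}
a=\frac{2k}{p-k},\qquad b=n-2k-ka,\qquad
c_{n,k}=\frac1k\binom{n-1}{k-1},\qquad
\Lambda=\bigl(c_{n,k}\,b\,a^k\bigr)^{\frac1{p-k}} .
\end{equation}
For $p>p_s$ we have $b>0$, and $-\Lambda|x|^{-a}$ solves \eqref{eq:main}.

\begin{theorem}\label{thm:main}
Let $1\le k<\frac n2$, $p_s<p<p^\sharp$ and $p\ne p_*$. If
$u\in C^2(B_1\setminus\{0\})\cap\Phi^k(B_1\setminus\{0\})$ is a
nonpositive solution of \eqref{eq:main}, then either the singularity is
removable, or
\[
\lim_{x\to0}|x|^{a}\,(-u(x))=\Lambda .
\]
In the second case $r^au(r\,\cdot)\to-\Lambda|\cdot|^{-a}$ in
$C^\infty_{\loc}(\Rn\setminus\{0\})$ as $r\to0$.
\end{theorem}

To our knowledge, the case $p>p_*$ is new even for $k=1$, where it removes
the growth hypothesis of \cite{BV}. For $p=p_*$, a \emph{Fowler solution}
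is a $k$-convex solution in $\Rn\setminus\{0\}$ of the form
$-|x|^{-a}X(\log|x|)$, with $X$ positive and periodic, possibly constant.
These solutions are described in Lemma~\ref{lem:ode}.

\begin{theorem}\label{thm:critical}
Let $1\le k<\frac n2$ and $p=p_*$, and let $u$ be as in
Theorem~\ref{thm:main}. Then either the singularity is removable, or there
is a Fowler solution $U$ such that, for every $\gamma\in(0,1)$,
\[
u(x)=\bigl(1+O(|x|^\gamma)\bigr)U(x)\qquad\text{as }x\to0 .
\]
\end{theorem}

The upper endpoint is optimal for every $k$.

\begin{theorem}\label{thm:sharp}
Let $n>2k+1$ and $p=p^\sharp$. There are nonconstant positive functions
$\varphi\in C^\infty(\Sn)$, arbitrarily close to $\Lambda$, such that
$-|x|^{-a}\varphi(x/|x|)$ is a $k$-convex solution of $F_k[u]=(-u)^p$ in
$\Rn\setminus\{0\}$.
\end{theorem}

Together with \cite[Theorems~1.2 and~1.3]{MZ}, these theorems give the
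classification for all $1<p<p^\sharp$, and hence for all $p>1$ when
$n=2k+1$. We do not classify the singularities for $p\ge p^\sharp$.

The proofs rest on one inequality. Let $\R$ be the reflection in a
hyperplane that misses the origin. On the side away from the origin,
replace $u(x)$ by the maximum of $u$ over the segment $[\R x,x]$. The
resulting function is a subsolution and is monotone in the normal
direction. The Pohozaev identity for translations then bounds its excess
Hessian mass, weighted by the normal derivative, by a constant that does
not depend on the hyperplane. After rescaling a ball of radius $r$ to unit
size, this constant is multiplied by $r^\kappa$, where
\begin{equation}\label{eq:kappa}
\kappa=(k+1)a-(n-1-2k),
\end{equation}
and $\kappa>0$ exactly when $p<p^\sharp$. The excess therefore disappears
in blow-up limits, which turn out to be radial. Comparing the two ends of
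a chord of a level set is the idea behind Brock's local symmetry
\cite{Br}, used for singular solutions in \cite{Y,XY}. Our inequality,
however, is proved for $u$ itself, before any bound on $u$ is known, and
it is also the source of the upper bound. We do not use the results of
\cite{DFGQ}.

Section~\ref{sec:prelim} collects the known estimates and treats radial
solutions. The reflection inequality is proved in
Section~\ref{sec:reflection} and applied to blow-up limits in
Section~\ref{sec:blowup}. Theorems~\ref{thm:main}, \ref{thm:critical}
and~\ref{thm:sharp} are proved in Sections~\ref{sec:noncritical},
\ref{sec:critical} and~\ref{sec:endpoint}, respectively.

\section{Subsolutions and radial solutions}\label{sec:prelim}

We first list the results taken from the literature. We then introduce a
convex class of subsolutions, classify radial solutions, and prove a
criterion for removability.

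Until the end of Section~\ref{sec:critical} we assume $p_s<p<p^\sharp$,
and $u\not\equiv0$ is a solution as in the first two theorems. By the
strong maximum principle $u<0$, so $D^2u\in\Gamma_k$. From now on a
\emph{solution} is a negative $C^2$ solution with Hessian in $\Gamma_k$.
Solutions are smooth by elliptic regularity, and real analytic by
\cite{Mo}. The class of solutions is invariant under isometries and under
$v\mapsto r^av(r\,\cdot)$. We write
\[
\eta=\frac{n-2k}{k}>a,\qquad f(s)=\max\{-s,0\}^p,\qquad
\D[v]=\sigma_k(D^2v)-f(v),
\]
and
\[
\phi_y(r)=r^a\max_{|x-y|=r}|u(x)|,\qquad \phi=\phi_0 .
\]
The Newton tensor $T_{k-1}=D\sigma_k$ is positive definite on $\Gamma_k$,
and $T_{k-1}(D^2v)$ is divergence free for every smooth $v$.

\subsection{Known estimates}

\begin{enumerate}[label=\textup{(\Alph*)}]
\item\label{f:TW} (\cite{TW1,TW2}) The $k$-convex functions are
subharmonic. Their class is closed under $L^1_{\loc}$ convergence, and
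Hessian measures converge weakly under this convergence. If $v,w$ are
$k$-convex in a ball $B$ and continuous on $\overline B$, with
$F_k[v]\ge F_k[w]$ in $B$ and $v\le w$ on $\partial B$, then $v\le w$.

\item\label{f:Lab} (\cite[Theorem~2.1]{La}) Let $v\le0$ be $k$-convex in
$B_{3R}(x)$, and set
$\mathcal W(r)=\int_0^r\bigl(t^{2k-n}F_k[v](B_t(x))\bigr)^{1/k}\,dt/t$.
Then, with $C=C(n,k)$,
\[
C^{-1}\mathcal W(R/8)\le-v(x)\le C\,\mathcal W(2R)+C\inf_{B_R(x)}(-v).
\]

\item\label{f:MZ} (\cite[Lemma~2.4 and Proposition~2.1]{MZ}) The function
$u$ extends to an element of $\Phi^k(B_1)$ with
$F_k[u]=M\delta_0+(-u)^p\,dx$, $M\ge0$. A $k$-convex function whose
Hessian measure has a density in $L^q$, $q>\frac n{2k}$, is locally
H\"older continuous.

\item\label{f:grad} (\cite{Tr}, \cite[Section~3]{CW}) A solution $v$ in
$B_{2R}$ with $|v|\le K$ satisfies $|\nabla v|\le C(n,k,p,K,R)$ in $B_R$.

\item\label{f:Pog} (\cite[Theorem~4.1]{CW}) Let $v\le-\tau<0$ be a
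solution near the closure of a bounded open set $\Omega$. Let $w$ be
smooth on $\overline\Omega$, with $D^2w\in\Gamma_k$, $w>v$ in $\Omega$ and
$w=v$ on $\partial\Omega$. Then $(w-v)^4|D^2v|\le C$ in $\Omega$, where $C$
depends only on $n,k,p,\tau$ and on upper bounds for
$\operatorname{diam}\Omega$ and for the $C^1$ norms of $v$ and $w$.

\item\label{f:CNS} (\cite{CNS}) In a ball $B$, the equation
$\sigma_k(D^2h)=\text{const}>0$ with smooth Dirichlet data has a solution
$h\in C^\infty(\overline B)$ with $D^2h\in\Gamma_k$.
\end{enumerate}

\subsection{A convex class of subsolutions}

Put $G=\sigma_k^{1/k}$ and $g=f^{1/k}$. The function $g$ is convex and
nonincreasing. Let $\mathcal L=\{DG(A):A\in\Gamma_k\}$, a rotation
invariant family of positive definite matrices. We call $v$ a
\emph{subsolution} if $v,g(v)\in L^1_{\loc}$ and
\[
\tr(L\,D^2v)\ge g(v)\quad\text{in distributions, for every }L\in\mathcal L.
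\]

For $v\in C^2$ this means $D^2v\in\overline\Gamma_k$ and $\D[v]\ge0$.
Indeed, $G$ is concave and homogeneous of degree one, so
$G(A)\le\tr(LA)$ on $\overline\Gamma_k$, with equality for $L=DG(A)$.
Conversely, suppose $\tr(LA)\ge\gamma\ge0$ for all $L\in\mathcal L$. Then
$G(A+tI)\ge\gamma+tG(I)$ whenever $t>0$ and $A+tI\in\Gamma_k$. Since $G$
vanishes on $\partial\Gamma_k$, we can decrease $t$ to $0$.

\begin{lemma}\label{lem:sub}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Averages of subsolutions are subsolutions. In particular, so are
their mollifications.
\item A locally semiconvex function that is touched from below at each
point by a smooth subsolution is a subsolution.
\item The function $u$ is a subsolution in all of $B_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Jensen's inequality. In (ii), the inequality holds for the
Alexandrov Hessian almost everywhere, and the singular part of the
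distributional Hessian is nonnegative. For (iii), $u$ is bounded above and
points are polar, so $\tr(L\,D^2u)$ is a nonnegative measure in $B_1$.
Away from the origin its density is at least $g(u)$.
\end{proof}

\subsection{Radial profiles}

A \emph{profile} is a function $\psi<0$ on $(0,\infty)$ with $\psi'>0$ and
\begin{equation}\label{eq:radial}
c_{n,k}\bigl(r^{n-k}(\psi')^k\bigr)'=r^{n-1}(-\psi)^p ,
\end{equation}
which is the radial form of \eqref{eq:main}. In the variables $t=\log r$,
$X=-r^a\psi$, $Y=r^{a+1}\psi'$, it becomes
\begin{equation}\label{eq:system}
\dot X=aX-Y,\qquad \frac{d}{dt}Y^k=\frac{X^p}{c_{n,k}}-bY^k .
\end{equation}
The only equilibrium in the open quadrant is $(\Lambda,a\Lambda)$. Define
\[
E=\frac{kY^{k+1}+(aX)^{k+1}}{k+1}-aXY^k+\Psi(X),\qquad
\Psi(X)=\frac{X^{p+1}}{c_{n,k}(p+1)}-\frac{ba^kX^{k+1}}{k+1}.
\]
By Young's inequality $E\ge\Psi(X)$, with equality only for $Y=aX$. Hence
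$E$ has a unique, nondegenerate minimum $E_\Lambda=\Psi(\Lambda)<0$ at the
equilibrium. Differentiation gives
\begin{equation}\label{eq:dE}
\dot E=(a-b)(Y-aX)\bigl(Y^k-(aX)^k\bigr),
\end{equation}
and $a-b$ has the sign of $p_*-p$. Radial solutions have been studied
before, for instance in \cite{WL}; we prove the facts we need.

\begin{lemma}\label{lem:ode}
Let $\psi$ be a profile.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $p<p_*$, then $X\to\Lambda$ as $r\to0$. Either $X\equiv\Lambda$,
or $X\to0$ as $r\to\infty$.
\item If $p>p_*$, then $X\to\Lambda$ as $r\to\infty$. Either
$X\equiv\Lambda$, or $X\to0$ as $r\to0$.
\item If $p=p_*$, then $E$ is a constant in $[E_\Lambda,0]$. If $E<0$,
then $X$ is periodic in $t$, and $E$ determines $X$ up to translation. If
$E=0$, then $X\to0$ at both ends, and $Y/X\to\eta$ as $r\to\infty$.
\item At most one profile satisfies $\psi(0+)=-1$.
\end{enumerate}
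\end{lemma}

\begin{proof}
The function $r^{n-k}(\psi')^k$ increases. Integrating $\psi'$ over
$(r,\infty)$, and \eqref{eq:radial} over $(0,r)$, we get
\[
\frac{X^p}{n\,c_{n,k}}\le Y^k\le(\eta X)^k .
\]
So the orbit is bounded, and its limit points other than $(0,0)$ lie in
the open quadrant.

Let $p\ne p_*$. By \eqref{eq:dE} and the invariance of limit sets, the
orbit converges at each end either to $(0,0)$, where $E=0$, or to
$(\Lambda,a\Lambda)$, where $E=E_\Lambda$. If the two limits agree, then
$E$ is constant, so $Y\equiv aX$ and $X\equiv\Lambda$. Otherwise the sign
in \eqref{eq:dE} determines their order. This proves (i) and (ii).

Let $p=p_*$. A negative level set of $E$ is the equilibrium or a closed
curve in the open quadrant without equilibria, which settles the case
$E<0$. Suppose $E\ge0$. At a critical point of $X$ we have
$\Psi(X)=E\ge0$, so $X>\Lambda$ and $\ddot X=-\dot Y<0$. Thus $X$ has at
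most one critical point and converges at both ends. A positive limit would
give an equilibrium with $E\ge0$. Hence $X\to0$ at both ends, $E=0$, and
$Y>aX$ for large $t$. Since $a=b$, the equation $E=0$ reads
\[
\frac{k}{k+1}\frac YX-a=-\frac{X^p}{c_{n,k}(p+1)Y^k},
\]
and therefore $Y/X\to a(k+1)/k=\eta$.

For (iv), note that $r^{n-k}(\psi')^k=r^bY^k\to0$ as $r\to0$. Thus
\[
\psi(r)=-1+\int_0^r\Bigl(c_{n,k}^{-1}\,s^{k-n}
\int_0^s\sigma^{n-1}(-\psi)^p\,d\sigma\Bigr)^{1/k}ds .
\]
Two such profiles satisfy
$\sup_{(0,r]}|\psi_1-\psi_2|\le Cr^2\sup_{(0,r]}|\psi_1-\psi_2|$ for small
$r$. They agree near $0$, and hence everywhere.
\end{proof}

\subsection{A removability criterion}

The next proof uses a barrier made of two powers, as in
\cite[Lemma~3.1]{XY}.

\begin{lemma}\label{lem:remove}
The singularity is removable if and only if $\phi(r)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Only sufficiency needs proof. For $0<\beta<\eta$, the function
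$-|x|^{-\beta}$ has Hessian in $\Gamma_k$ and
$G(D^2(-|x|^{-\beta}))=\mu_\beta|x|^{-\beta-2}$ with $\mu_\beta>0$. Fix
$0<\beta<2k/p$ and put $h=-|x|^{-\beta}-\eps|x|^{-a}$. By concavity,
$G(D^2h)\ge\mu|x|^{-2}|h|$, where $\mu=\min\{\mu_\beta,\mu_a\}$.

Since $\phi\to0$, there is $r_0$ such that $G(D^2u)<\mu|x|^{-2}|u|$ for
$0<|x|\le r_0$. Also $u/h\to0$ at the origin. At an interior maximum of
$u/h$, with value $t$, the function $th$ would touch $u$ from below and
give $G(D^2u)\ge\mu|x|^{-2}|u|$. So the maximum is attained on
$\partial B_{r_0}$. Letting $\eps\to0$ yields $|u|\le C|x|^{-\beta}$.

A mass $M>0$ in \ref{f:MZ} would imply $|u|\ge c|x|^{-\eta}$ by
\ref{f:Lab}, so $M=0$. As $\beta p<2k$, the density $(-u)^p$ lies in $L^q$
near the origin for some $q>\frac n{2k}$, and \ref{f:MZ} applies.
\end{proof}

\section{The reflection inequality}\label{sec:reflection}

We begin with a Pohozaev identity for translations in a half-space. We
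apply it to the reflection envelope of a smooth subsolution, and then pass
to $u$ by approximation. Write $x=(x_1,x')$, $H=\{x_1>\lambda\}$ and
$\Pi=\partial H$, and let $\R$ be the reflection in $\Pi$. We denote by
$\varrho_h$ a radial mollifier supported in $B_h$.

\subsection{The reflection envelope}

\begin{lemma}\label{lem:identity}
Let $v_0,v_1\in C^\infty(\overline H)$ agree outside a bounded set. Put
$\varphi=v_1-v_0$ and $v_s=v_0+s\varphi$. Then
\begin{equation}\label{eq:identity}
\int_H\Bigl[\sigma_k(D^2v_s)\,\partial_1v_s\Bigr]_{s=0}^{s=1}
=-\frac12\int_\Pi
\Bigl[(\partial_1v_s)^2\sigma_{k-1}(D^2_{x'}v_s)\Bigr]_{s=0}^{s=1}
-\int_0^1\!\!\int_\Pi\varphi\,\sigma_k(D^2_{x'}v_s)\,dx'\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $z=\partial_1v_s$, $A=D^2v_s$, $A'=D^2_{x'}v_s$, $T=T_{k-1}(A)$ and
$T'=T_{k-2}(A')$, with $T'=0$ if $k=1$. Since $T$ is divergence free and
$T^{ij}z_{ij}=\partial_1\sigma_k(A)$,
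\[
\frac{d}{ds}\bigl(\sigma_k(A)z\bigr)
=\dv\bigl(zT\nabla\varphi-\varphi T\nabla z+\varphi\,\sigma_k(A)e_1\bigr).
\]
Let Greek indices run from $2$ to $n$. The expansion
$\sigma_k(A)=\sigma_k(A')+A_{11}\sigma_{k-1}(A')
-T'^{\alpha\beta}A_{1\alpha}A_{1\beta}$ gives
\[
T^{11}=\sigma_{k-1}(A'),\qquad T^{1\alpha}=-T'^{\alpha\beta}z_\beta,\qquad
T^{1j}z_j=\sigma_k(A)-\sigma_k(A').
\]
So the first component of the vector field is
\[
z\varphi_1\sigma_{k-1}(A')-\tfrac12T'^{\alpha\beta}\varphi_\alpha(z^2)_\beta
+\varphi\,\sigma_k(A').
\]
After integration by parts on $\Pi$, the middle term becomes
$\frac12z^2T'^{\alpha\beta}\varphi_{\alpha\beta}$. The first two terms
then add up to $\frac12\frac{d}{ds}\bigl(z^2\sigma_{k-1}(A')\bigr)$. The
divergence theorem and integration in $s$ give \eqref{eq:identity}.
\end{proof}

\begin{lemma}\label{lem:envelope}
Let $\lambda>0$. Let $w\in C^\infty(\Rn)$ be a subsolution of the form
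$A|x|^2+A_0$ for $|x|\ge1$, where $A,A_0$ are constants. For $x\in H$ set
\[
V(x)=\max_{[\R x,\,x]}w,\qquad V_h(x)=(V*\varrho_h)(x+2he_1).
\]
Then $V_h$ is a smooth subsolution on $\overline H$ with
$\partial_1V_h\ge0$, and
\begin{equation}\label{eq:envelope}
\lim_{h\to0}\int_{H\cap B_2}\D[V_h]\,\partial_1V_h
=\int_{H\cap B_2}\D[w]\,\partial_1w .
\end{equation}
\end{lemma}

\begin{proof}
We have $V(x)=\max_{|\tau|\le1}w(\lambda+\tau(x_1-\lambda),x')$. Thus $V$
is locally semiconvex, and it is nondecreasing in $x_1$. At each point of
$H$ it is touched from below by $w$, by $w\circ\R$, or by a translate of
$w$, according as the maximum is attained at $\tau=1$, at $\tau=-1$, or in
between. By Lemma~\ref{lem:sub}, $V$ and $V_h$ are subsolutions.

Since $\lambda>0$, the segment $[\R x,x]$ lies in $\overline B_{|x|}$. The
maximum principle for $w$ therefore gives $V=w$ for $|x|\ge1$. Put
$w_h=(w*\varrho_h)(\cdot+2he_1)$. For small $h$ we have $V_h=w_h$ outside
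$B_{3/2}$, and we apply Lemma~\ref{lem:identity} with $v_0=w_h$ and
$v_1=V_h$. We claim that on $\Pi\cap B_2$, as $h\to0$:
\begin{enumerate}[label=(\alph*)]
\item $\varphi=V_h-w_h=O(h)$;
\item $(\partial_1V_h)^2=(\partial_1w)^2+O(h)$, and the same holds for
$w_h$;
\item all minors of $D^2_{x'}v_s$ are bounded in $L^1$, uniformly in $h$
and $s$.
\end{enumerate}
Claim (a) is clear. For (b), consider a point with $0<x_1-\lambda<3h$. If
$|\partial_1w(\lambda,x')|>Ch$ with $C$ large, then $w$ is strictly
monotone on the segment, so $V$ equals $w$ or $w\circ\R$ near the point.
Otherwise $\partial_1w=O(h)$ on the segment. In both cases
$\partial_1V=|\partial_1w(\lambda,x')|+O(h)$ almost everywhere, and (b)
follows.

For (c), the functions $q=v_s(\lambda,\cdot)+C|x'|^2$ are convex and
locally uniformly Lipschitz, with $C$ independent of $h$ and $s$. All
minors of $D^2q$ are bounded by a multiple of $\det(I+D^2q)$. The integral
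of this determinant is the volume of the image of $\mathrm{id}+\nabla q$,
which is bounded.

By (a) and (c), the last term of \eqref{eq:identity} is $O(h)$. By (b) and
(c), we may replace $(\partial_1v_s)^2$ by the fixed smooth function
$\chi=(\partial_1w)^2$ in the first term, with an error $O(h)$. Two
integrations by parts then give
\[
\int_\Pi\chi\Bigl[\sigma_{k-1}(D^2_{x'}v_s)\Bigr]_{s=0}^{s=1}
=\int_0^1\!\!\int_\Pi\varphi\,
T_{k-2}^{\alpha\beta}(D^2_{x'}v_s)\,\chi_{\alpha\beta}\,dx'\,ds=O(h).
\]
Finally, if $F'=f$, then
\[
\int_H\bigl(f(V_h)\partial_1V_h-f(w_h)\partial_1w_h\bigr)
=-\int_\Pi\bigl(F(V_h)-F(w_h)\bigr)=O(h).
\]
Since $w_h\to w$ smoothly, \eqref{eq:envelope} follows.
\end{proof}

\subsection{A uniform bound for the excess mass}

Now let $\Pi$ be any hyperplane, with unit normal $e$ and reflection $\R$.
Let $B$ be an open ball whose closure lies strictly on the side to which
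$e$ points, and let $\widehat B$ be the convex hull of
$\overline B\cup\R\overline B$. For $m>0$ and $v$ of class $C^1$ near
$\widehat B$, consider the following condition: for all
$x\in\overline B$,
\begin{equation}\label{eq:cond}
\partial_ev(x)>m,\qquad \partial_ev(\R x)<-m,\qquad
v<\max\{v(x),v(\R x)\}\ \text{ on }(\R x,x).
\end{equation}
This condition persists under small $C^1$ perturbations of $v$ and small
parallel displacements of $\Pi$. Indeed, $v$ stays strictly monotone near
the ends of the segments, and elsewhere the last inequality has a uniform
gap.

\begin{proposition}\label{prop:reflection}
There is a constant $C_0=C_0(u)$ with the following property. Suppose that
$0\notin\Pi$, that $e$ points away from the origin, that
$\widehat B\subset B_{1/4}\setminus\{0\}$, and that $u$ satisfies
\eqref{eq:cond}. Let $W=\max\{u,u\circ\R\}$. Then
$\nu=F_k[W]-f(W)\,dx$ is a nonnegative measure in $B$, and
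\begin{equation}\label{eq:reflection}
m\,\nu(B)\le C_0 .
\end{equation}
\end{proposition}

\begin{proof}
We first extend $u$. Let $q=A(|x|^2-\frac14)$, with $A$ so large that
$q<u-1$ on $\partial B_{1/4}$, $q>1$ on $\partial B_{3/4}$, and
$G(D^2q)\ge g(u)$ on the annulus between these spheres. Let
$\mathfrak m(s,t)\ge\max\{s,t\}$ be a regularized maximum: it is smooth,
convex and nondecreasing in each variable,
$\mathfrak m_s+\mathfrak m_t=1$, and $\mathfrak m=\max\{s,t\}$ for
$|s-t|\ge1$. Define $\bar u=u$ in $B_{1/4}$, $\bar u=\mathfrak m(u,q)$ in
the annulus, and $\bar u=q$ outside $B_{3/4}$.

In the annulus, concavity gives $G(D^2\bar u)\ge g(u)\ge g(\bar u)$. Hence
$\bar u$ is a subsolution in $\Rn$, smooth away from the origin, with
$\D[\bar u]=0$ in $B_{1/4}\setminus\{0\}$. Put
\[
C_0=\int_{B_2\setminus B_{1/4}}\D[\bar u]\,|\nabla\bar u| .
\]

Rotate so that $e=e_1$, and apply Lemma~\ref{lem:envelope} to
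$w=\bar u*\varrho_\eps$. For small $\eps$, $w$ satisfies \eqref{eq:cond}.
So in $B$ we have $V=\max\{w,w\circ\R\}$ and $\partial_1V\ge m$. The
integrand on the left of \eqref{eq:envelope} is nonnegative everywhere.
Hence, for $\chi\in C_c(B)$ with $0\le\chi\le1$, weak continuity of
Hessian measures gives
\[
0\le m\int\chi\,\bigl(dF_k[V]-f(V)\,dx\bigr)
\le\int_{H\cap B_2}\D[w]\,\partial_1w .
\]
Let $\eps\to0$. The middle term tends to $m\int\chi\,d\nu$. Since
$0\notin\overline H$, the right side tends to
$\int_{H\cap B_2}\D[\bar u]\,\partial_1\bar u$, which is at most $C_0$.
\end{proof}

\section{Radial symmetry of blow-up limits}\label{sec:blowup}

In this section we show that rescalings of $u$ converge smoothly away from
a small exceptional set, and that their limits are radial. The centers of
the rescalings need not be the origin.

A closed countable set $\Sigma\subset\Rn$ is called \emph{sparse} if, for
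each $R$, the set $\Sigma\cap\overline B_R$ can be covered by
$O(\log\frac1\eps)$ balls of radius $\eps$ as $\eps\to0$.

\begin{definition}\label{def:controlled}
Let $x_j\to0$ and $r_j\to0$, and put
\[
U_j(\xi)=r_j^a\,u(x_j+r_j\xi),\qquad o_j=-x_j/r_j .
\]
The sequence $U_j$ is \emph{controlled off} a sparse set $\Sigma$ if
$\Sigma$ contains all limit points of $(o_j)$ and there is $K$ such that,
for every compact $\mathcal K\subset\Rn\setminus\Sigma$,
\begin{equation}\label{eq:controlled}
\limsup_{j\to\infty}\,\sup_{\mathcal K}|U_j|
\le K\bigl(1+\dist(\mathcal K,\Sigma)^{-a}\bigr).
\end{equation}
We allow $\Sigma=\emptyset$, in which case the right side is $K$.
\end{definition}

\begin{theorem}\label{thm:blowup}
Let $U_j$ be controlled off $\Sigma$. Then a subsequence converges either
to $0$, locally uniformly in $\Rn\setminus\Sigma$, or to
$\psi(|\xi-\zeta|)$ in $C^\infty_{\loc}(\Rn\setminus\Sigma)$, for some
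profile $\psi$ and some $\zeta\in\Rn$.
\end{theorem}

We call $\zeta$ the \emph{center} of the limit.

\subsection{Smooth convergence}

By \ref{f:grad} and \ref{f:TW}, a subsequence converges locally uniformly
in $\Rn\setminus\Sigma$, and in $L^1_{\loc}(\Rn)$, to some
$U\in\Phi^k(\Rn)$. The limit satisfies $F_k[U]=(-U)^p$ off $\Sigma$.
Assume $U\not\equiv0$. Then $U$ is not constant, so $U<s:=\sup U\le0$
everywhere.

\begin{lemma}\label{lem:smooth}
The convergence holds in $C^\infty_{\loc}(\Rn\setminus\Sigma)$.
\end{lemma}

\begin{proof}
Fix $\xi_0\notin\Sigma$ and put $4\tau=s-U(\xi_0)$. We construct a barrier
for \ref{f:Pog}. Let $B=B_R(\xi_0)$ with $\partial B\cap\Sigma=\emptyset$,
and let $\delta>0$. By \ref{f:CNS}, there is a smooth $h$ with
\[
D^2h\in\Gamma_k,\quad\sigma_k(D^2h)=\binom nk\Bigl(\frac\delta{R^2}\Bigr)^k
\ \text{ in }B,\qquad U-\delta<h<U\ \text{ on }\partial B .
\]
Clearly $h\le s$. The function $U-h+\delta R^{-2}|\xi-\xi_0|^2$ has no
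interior maximum, because at such a point
$D^2h-2\delta R^{-2}I\in\overline\Gamma_k$, which makes $\sigma_k(D^2h)$
too large. Hence $h\ge U-2\delta$. Applying \ref{f:Lab} to $h-s$ gives
\[
s-h(\xi_0)\le C\delta+C\inf_{B_{R/3}(\xi_0)}(s-U).
\]
We fix $R$ large and $\delta$ small so that $h(\xi_0)>s-\tau$.

Next cover $\Sigma\cap B$ by $N=O(\log\frac1\eps)$ balls $B_\eps(y_i)$
with $y_i\in\Sigma\cap B$. On
$\Omega=B\setminus\bigcup_i\overline{B_{2\eps}(y_i)}$ define
\[
w(\xi)=h(\xi)-\tau
-2K\eps^{-a}\sum_{i=1}^N\Bigl(\frac{2\eps}{|\xi-y_i|}\Bigr)^{\eta}.
\]
Since $-|\xi|^{-\eta}$ is $k$-convex, $D^2w\in\Gamma_k$. Also $w\le-\tau$.
For small $\eps$, the points of $\partial\Omega\cap B$ are at distance at
least $\eps$ from $\Sigma$, so $U\ge-2K\eps^{-a}$ there by
\eqref{eq:controlled}. Thus $w<U$ on all of $\partial\Omega$. At $\xi_0$
the last term of $w$ is $O(\eps^{\eta-a}\log\frac1\eps)$. We can therefore
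fix $\eps$ so that $w(\xi_0)>U(\xi_0)+\tau$.

For large $j$, the set $\{\xi\in\Omega:U_j<w\}$ is compactly contained in
$\Omega$, and $w-U_j\ge\tau/2$ on a fixed ball about $\xi_0$. By
\ref{f:grad} and \ref{f:Pog}, $D^2U_j$ is bounded on this ball. The
equation is then uniformly elliptic there, and the Evans--Krylov and
Schauder estimates bound all derivatives.
\end{proof}

In particular, $U$ is a real analytic solution in $\Rn\setminus\Sigma$.

\subsection{Symmetry across chords}

A \emph{chord} is a segment $[y,z]\subset\Rn\setminus\Sigma$ such that,
with $e=(z-y)/|z-y|$,
\[
U(y)=U(z),\qquad U<U(z)\ \text{ on }(y,z),\qquad
\partial_eU(y)<0<\partial_eU(z).
\]

\begin{lemma}\label{lem:chord}
The limit $U$ is symmetric in the perpendicular bisector of every chord.
\end{lemma}

\begin{proof}
Let $\Pi$ be the bisector and $\R$ the reflection in it. Choose parallel
hyperplanes $\Pi_j\to\Pi$ with $o_j\notin\Pi_j$, and let $\R_j$ be the
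reflections. After passing to a subsequence and possibly exchanging $y$
and $z$, we may assume that $o_j$ lies on the same side of $\Pi_j$ as $y$.

The function $U$ satisfies \eqref{eq:cond} on a small ball $B$ centered at
$z$, for some $m>0$. For large $j$, so does $U_j$ with respect to $\Pi_j$.
Put $W_j=\max\{U_j,U_j\circ\R_j\}$. The rescaling multiplies gradients by
$r_j^{a+1}$ and Hessian masses by $r_j^{k(a+2)-n}$. Hence
Proposition~\ref{prop:reflection} gives
\[
m\,\bigl(F_k[W_j]-f(W_j)\,d\xi\bigr)(B)\le C_0\,r_j^{\kappa}
\longrightarrow0 ,
\]
with $\kappa>0$ as in \eqref{eq:kappa}. So $W=\max\{U,U\circ\R\}$
satisfies $F_k[W]=f(W)\,d\xi$ in $B$.

Let $\omega=U-U\circ\R$. We claim that $\nabla\omega=0$ at every zero
$\xi_1\in B$ of $\omega$. Suppose not, and consider
\[
v=\tfrac12(U+U\circ\R)+N\omega^2-\eps|\xi-\xi_1|^2 .
\]
Fix $\eps$ so that
$A=\frac12D^2(U+U\circ\R)(\xi_1)-2\eps I\in\Gamma_k$. Then
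\[
\sigma_k(D^2v(\xi_1))=\sigma_k(A)
+2N\,T_{k-1}(A)\nabla\omega(\xi_1)\cdot\nabla\omega(\xi_1),
\]
which exceeds $f(W(\xi_1))$ when $N$ is large. On a small ball
$B_r(\xi_1)$ we then have $D^2v\in\Gamma_k$ and $F_k[v]\ge F_k[W]$. Since
$W=\frac12(U+U\circ\R)+\frac12|\omega|$, we also have $v+\eps r^2\le W$ on
$\partial B_r(\xi_1)$. The comparison principle in \ref{f:TW} now
contradicts $v(\xi_1)=W(\xi_1)$. This proves the claim.

As the difference of two solutions, $\omega$ satisfies a linear uniformly
elliptic equation in $B$ with bounded coefficients, and $\omega(z)=0$. If
$\omega$ did not vanish identically near $z$, some ball in
$\{\omega\ne0\}$ would touch the zero set inside $B$. Hopf's lemma would
then contradict the claim. So $\omega=0$ near $z$. The open set
$\Rn\setminus(\Sigma\cup\R\Sigma)$ is connected, and $\omega$ vanishes on
it by analyticity. Subharmonic functions that agree almost everywhere are
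equal, so $U=U\circ\R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Fix $\xi_0\notin\Sigma$. The means of the subharmonic function $U$ over
$\partial B_R(\xi_0)$ increase to $s=\sup U$. Hence, along some sequence
$R_i\to\infty$, we have $U(\xi_0\pm R_ie)\to s$ for almost every
$e\in\Sn$. For almost every $e$, the line $\xi_0+\mathbb Re$ also misses
$\Sigma$. On such a line choose a regular value $t\in(U(\xi_0),s)$ of the
restriction of $U$. The closure of the component of $\{U<t\}$ containing
$\xi_0$ is a chord. By Lemma~\ref{lem:chord}, $U$ has a hyperplane of
symmetry normal to $e$, for almost every $e$.

The translations preserving $U$ form a closed subgroup of $\Rn$. It is
invariant under a dense set of linear reflections, and hence under $O(n)$.
If it were nontrivial it would be all of $\Rn$, and $U$ would be constant.
So $U$ has no nonzero period.

Composing the reflections in $n$ mutually orthogonal hyperplanes of
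symmetry, we see that $U$ is even about some point $\zeta$. Two distinct
such points would produce a period. Therefore every hyperplane of symmetry
contains $\zeta$, and by density $U=\psi(|\xi-\zeta|)$.

Every sphere contains points outside $\Sigma$, so $\psi$ is smooth and
solves \eqref{eq:radial} on $(0,\infty)$. Subharmonicity gives
$\psi'\ge0$, and then \eqref{eq:radial} gives $\psi'>0$.
\end{proof}

\section{The subcritical and supercritical ranges}\label{sec:noncritical}

This section proves Theorem~\ref{thm:main}. Below $p_*$, the upper bound
follows at once from Theorem~\ref{thm:blowup}. Above $p_*$, we must first
rule out clusters of concentration points. Throughout, let
\[
\rho(x)=|u(x)|^{-1/a},\qquad u_r(\xi)=r^au(r\xi).
\]

\subsection{Point selection}

The following is the usual doubling argument; compare \cite{PQS}. It
applies to all $p_s<p<p^\sharp$.

\begin{lemma}\label{lem:select}
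Let $N$ be a closed set containing $0$. Suppose that $\dist(x,N)/\rho(x)$
is unbounded in every punctured neighborhood of $0$. Then there are
$x_j\to0$ and $r_j\to0$, with $\dist(x_j,N)/r_j\to\infty$, such that
$U_j\to\psi(|\xi-\zeta|)$ in $C^\infty_{\loc}(\Rn)$ for a bounded profile
$\psi$.
\end{lemma}

\begin{proof}
Take $x_j'\to0$ with $d_j/\rho(x_j')\to\infty$, where
$d_j=\dist(x_j',N)$. Put $\sigma_j(x)=d_j/2-|x-x_j'|$, and let $x_j$
maximize $\sigma_j/\rho$ on $\{\sigma_j\ge0\}$. With $r_j=\rho(x_j)$ we
have $\sigma_j(x_j)/r_j\to\infty$, and $\rho\ge r_j/2$ on the ball of
radius $\sigma_j(x_j)/2$ about $x_j$. So $U_j(0)=-1$, and $|U_j|\le2^a$ on
balls that exhaust $\Rn$. Apply Theorem~\ref{thm:blowup} with
$\Sigma=\emptyset$.
\end{proof}

For $p<p_*$ there is no bounded profile, by Lemma~\ref{lem:ode}(i). Taking
$N=\{0\}$, we conclude that
\begin{equation}\label{eq:subbound}
\limsup_{r\to0}\phi(r)<\infty\qquad\text{if }p<p_* .
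\end{equation}

\subsection{Peaks in the supercritical range}

Our aim in this subsection is the following compactness statement. The
selection of isolated concentration points in its proof is modeled on
Schoen's blow-up analysis \cite{Sc}.

\begin{proposition}\label{prop:super}
Let $p_*<p<p^\sharp$ and $r_j\to0$. Then a subsequence of $u_{r_j}$
converges either to $0$, locally uniformly in $\Rn\setminus\{0\}$, or to
$\psi(|\xi-\zeta|)$ in $C^\infty_{\loc}(\Rn\setminus\{0,\zeta\})$, for
some profile $\psi$ and some $\zeta\in\Rn$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ode}(ii), (iv) and scaling, there is
$\delta\in(0,\Lambda/2]$ such that every bounded profile satisfies
\begin{equation}\label{eq:delta}
r^a|\psi(r)|\ge2\delta\quad\text{for }r\ge\mu,
\qquad\text{where }\psi(0+)=-\mu^{-a}.
\end{equation}
Call $y\in B_{1/4}\setminus\{0\}$ a \emph{peak} if
\[
\rho(y)<|y|,\qquad
u>u(y)\ \text{ on }\overline{B_{\rho(y)}(y)}\setminus\{y\},\qquad
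\phi_y(\rho(y))>\delta .
\]
Let $S$ be the set of peaks, and let $N=S\cup\{0\}$. Distinct peaks
satisfy $|y-y'|>\max\{\rho(y),\rho(y')\}$. Hence only finitely many lie
outside any given neighborhood of $0$, and $N$ is closed. For $y\in S$ put
\[
d(y)=\min\Bigl\{\dist\bigl(y,N\setminus\{y\}\bigr),\
\inf\{r\in[\rho(y),|y|):\phi_y(r)\le\delta\}\Bigr\},
\]
with $\inf\emptyset=\infty$. Then $\rho(y)\le d(y)\le|y|$.

\step{Step 1: a bound in terms of the peaks.}
We claim that, near the origin,
\begin{equation}\label{eq:peakbound}
|u(x)|\le K\dist(x,N)^{-a}.
\end{equation}
Otherwise Lemma~\ref{lem:select} gives a limit $\psi(|\xi-\zeta|)$ with
$\psi(0+)=-\mu^{-a}$. It has a strict global minimum at $\zeta$. This
minimum is nondegenerate, since the Hessian there is a multiple of $I$ and
lies in $\Gamma_k$. For large $j$, $U_j$ therefore has a unique minimum
point on $\overline{B_{2\mu}(\zeta)}$, and this point tends to $\zeta$. By
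\eqref{eq:delta}, it corresponds to a peak of $u$ at distance $O(r_j)$
from $x_j$. This contradicts $\dist(x_j,N)/r_j\to\infty$.

\step{Step 2: every visible peak is the center.}
Let $x_j\to0$ and $r_j\to0$, and suppose that the closed sets
$(N-x_j)/r_j$ converge, in the sense of Kuratowski, to a sparse set
$\Sigma$. By \eqref{eq:peakbound}, $U_j$ is controlled off $\Sigma$. Let
$U$ be a limit given by Theorem~\ref{thm:blowup}. Suppose that $y_j\in S$
and
\[
(y_j-x_j)/r_j\to\zeta',\qquad d(y_j)/r_j\to d_\infty\in(0,\infty).
\]
We claim that $U\not\equiv0$, that its center is $\zeta'$, and that its
profile satisfies
\begin{equation}\label{eq:fat}
r^a|\psi(r)|\ge2\delta\qquad\text{for }r\ge d_\infty .
\end{equation}
We may assume that $\rho(y_j)/r_j\to\mu\in[0,d_\infty]$.

Suppose $\mu=0$. For $0<r<d_\infty$ the sphere $\partial B_r(\zeta')$
misses $\Sigma$, and the definition of $d$ gives
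$\max_{\partial B_r(\zeta')}|U|\ge\delta r^{-a}$. So $U$ is unbounded near
$\zeta'$, which must be its center. Lemma~\ref{lem:ode}(ii) then gives
$\psi=-\Lambda r^{-a}$.

Suppose $\mu>0$. By the definition of a peak and \ref{f:grad}, the $U_j$
are uniformly Lipschitz near $\zeta'$, and $U$ has a local minimum at
$\zeta'$ with value $-\mu^{-a}$. Since $\psi'>0$, this point is the
center, and \eqref{eq:fat} follows from \eqref{eq:delta}.

\step{Step 3: separation of the peaks.}
We claim that
\begin{equation}\label{eq:separation}
d(y)\ge c_0|y|\qquad\text{for all }y\in S
\end{equation}
for some $c_0>0$. Otherwise there are peaks $y_j'\to0$ with
$d(y_j')/|y_j'|\to0$. Put $\sigma_j(y)=|y_j'|/2-|y-y_j'|$, and let $x_j$
maximize $\sigma_j/d$ on the finite set $S\cap\{\sigma_j\ge0\}$. With
$r_j=d(x_j)$ we have $\sigma_j(x_j)/r_j\to\infty$. Every peak $y$ within
distance $\sigma_j(x_j)/2$ of $x_j$ satisfies
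\[
r_j/2\le d(y)\le\max\{r_j,|y-x_j|\}.
\]
Moreover $|o_j|\to\infty$. Along a subsequence, $(N-x_j)/r_j$ therefore
converges to a set $\Sigma\ni0$ whose points are at mutual distance at
least $\frac12$.

By Step~2, every point of $\Sigma$ is the center of the limit. Hence
$\Sigma=\{0\}$. For large $j$, no point of $N$ is then at distance $r_j$
from $x_j$, and the definition of $d(x_j)$ forces
$\phi_{x_j}(r_j)\le\delta$. In the limit $|\psi(1)|\le\delta$, which
contradicts \eqref{eq:fat} with $d_\infty=1$.

\step{Step 4: conclusion.}
Now take $x_j=0$ and any $r_j\to0$. Along a subsequence, $N/r_j$ converges
to a closed set $\Sigma\ni0$. By \eqref{eq:separation}, each dyadic
annulus contains a bounded number of points of $\Sigma$, so $\Sigma$ is
sparse. By Step~2, any point of $\Sigma\setminus\{0\}$ forces the limit to
be nonzero and is its center. Thus $\Sigma=\{0\}$ if the limit vanishes,
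and $\Sigma\subset\{0,\zeta\}$ otherwise.
\end{proof}

\subsection{Completion of the classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $p<p_*$, then by \eqref{eq:subbound} every sequence $u_{r_j}$ is
controlled off $\{0\}$. A nonzero limit is smooth away from the origin and
has an unbounded profile, so its center is $0$. If $p>p_*$, the limits are
described by Proposition~\ref{prop:super}.

Assume that the singularity is not removable. By Lemma~\ref{lem:remove},
some limit $U$ is nonzero. By Lemma~\ref{lem:ode}, the quantity
$r^a\max_{|\xi|=r}|U|$ tends to $\Lambda$, as $r\to0$ if $p<p_*$ and as
$r\to\infty$ if $p>p_*$. Consequently $\phi>\Lambda/2$ on a sequence of
intervals that shrink to $0$ and whose logarithmic lengths tend to
infinity.

We claim that $\phi>\Lambda/2$ near $0$. If not, these intervals lie in
components $(\alpha_j,\beta_j)$ of $\{\phi>\Lambda/2\}$ with
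\[
\alpha_j>0,\qquad\beta_j\to0,\qquad\beta_j/\alpha_j\to\infty,\qquad
\phi(\alpha_j)=\phi(\beta_j)=\Lambda/2 .
\]
For $p<p_*$, a limit of $u_{\alpha_j}$ has $X\ge\Lambda/2$ for $r\ge1$,
with equality at $r=1$. This contradicts Lemma~\ref{lem:ode}(i). For
$p>p_*$, a limit of $u_{\beta_j}$ is unbounded near $0$, so its center is
$0$. It has $X\ge\Lambda/2$ for $r\le1$, with equality at $r=1$. This
contradicts Lemma~\ref{lem:ode}(ii), and the claim is proved.

Every limit of $u_r$ is therefore centered at $0$ and has $X\ge\Lambda/2$
everywhere. By Lemma~\ref{lem:ode} it equals $-\Lambda|\xi|^{-a}$.
\end{proof}

\section{The Sobolev critical exponent}\label{sec:critical}

In this section $p=p_*$, so that $a=b=\frac{n-2k}{k+1}$ and $a(p+1)=n$. We
exclude concentration by a second envelope, taken along rays instead of
parallel lines. The Pohozaev integral then fixes the Fowler orbit, and a
linear estimate fixes the phase.

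\subsection{The Pohozaev integral and exclusion of bubbles}

For a smooth function $v<0$, put $\Z v=x\cdot\nabla v+av$,
$T=T_{k-1}(D^2v)$ and
\[
J[v]=\frac{(\Z v)\,T\nabla v-v\,T\nabla\Z v+v\,\sigma_k(D^2v)\,x}{k+1}
+\frac{|v|^{p+1}}{p+1}\,x .
\]
From $T^{ij}v_{ij}=k\sigma_k$ and
$T^{ij}(\Z v)_{ij}=x\cdot\nabla\sigma_k+k(a+2)\sigma_k$ we obtain the
Pohozaev identity (compare \cite{Ts})
\begin{equation}\label{eq:pohozaev}
\dv J[v]=\D[v]\,\Z v .
\end{equation}
Let $P(v,r)$ be the outward flux of $J[v]$ through $\partial B_r$. It is
invariant under the scaling of the equation. For a solution it does not
depend on $r$, and it vanishes if $v$ is a solution in the whole ball.
Substituting a profile gives
\begin{equation}\label{eq:PE}
P\bigl(\psi(|\cdot|),r\bigr)=c_{n,k}\,|\Sn|\,E .
\end{equation}
Fix
\[
\eps_0=\tfrac12\,4^{-a}\min_{1/8\le|x|\le3/4}|u| .
\]

\begin{lemma}\label{lem:nobubble}
Let $|x_0|<\frac18$, $0<r_0<\frac18$ and $r_0\ne|x_0|$, and put
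$v=u(x_0+\cdot)$. If $\Z v>0$ and $r_0^a|v|<\eps_0$ on $\partial B_{r_0}$,
then $P(v,r_0)<0$.
\end{lemma}

\begin{proof}
Choose $r_1\in(r_0,\frac18)$ so that $v$ is smooth and $\Z v>0$ for
$r_0\le|x|\le r_1$. Let $w=v*\varrho_\eps$ with $\eps$ small. By
Lemma~\ref{lem:sub}, $w$ is a smooth subsolution near
$\overline B_{5/8}$. By the maximum principle for $u$, we have $w\le-\mu$
there, with $\mu>0$ independent of $\eps$. For $r_0<r<\frac58$ and
$\theta\in\Sn$ define
\[
W(r\theta)=r^{-a}\max_{r_0\le s\le r}s^aw(s\theta).
\]
For small $\eps$ we have $\Z w>0$ on $r_0\le|x|\le r_1$. Hence $W=w$ for
$r\le r_1$, and the maximum is always attained at some $s>r_0$. So $W$ is
touched from below at each point by a dilate $\lambda^aw(\lambda\,\cdot)$
with $\lambda\le1$. It is also locally semiconvex, and therefore a
subsolution.

The function $r^aW$ is nondecreasing in $r$ and is at most $-\mu r_0^a$.
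It does not depend on $r$ for $\frac14\le r\le\frac12$, because in this
range $r^aw(r\theta)<-\eps_0<r_0^aw(r_0\theta)$.

Let $\widetilde W(x)$ be the average of $\lambda^aW(\lambda Ox)$ against a
smooth probability density supported near the identity of
$\mathbb R_+\times SO(n)$. This group acts transitively on
$\Rn\setminus\{0\}$, so $\widetilde W$ is a smooth subsolution. It
satisfies $\Z\widetilde W\ge0$ and $r^a\widetilde W\le-\mu r_0^a$, and
$\Z\widetilde W=0$ near $\partial B_{1/3}$. Fix $r_2\in(r_0,r_1)$. By
\eqref{eq:pohozaev}, $P(\widetilde W,r)$ is nondecreasing in $r$. Using
$\sigma_k(D^2\widetilde W)\ge|\widetilde W|^p$ on $\partial B_{1/3}$, we
get
\[
P(\widetilde W,r_2)\le P(\widetilde W,\tfrac13)
\le-\Bigl(\frac1{k+1}-\frac1{p+1}\Bigr)|\Sn|\,(\mu r_0^a)^{p+1}.
\]
Shrink the support of the density to the identity, and then let
$\eps\to0$. The left side tends to $P(v,r_2)=P(v,r_0)$, while the right
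side is a fixed negative number.
\end{proof}

\begin{proposition}\label{prop:fowler}
If the singularity is not removable, there is $E_0\in[E_\Lambda,0)$ such
that every sequence $u_{r_j}$ with $r_j\to0$ has a subsequence converging
in $C^\infty_{\loc}(\Rn\setminus\{0\})$ to a Fowler solution with $E=E_0$.
\end{proposition}

\begin{proof}
We first show that $\phi$ is bounded near $0$. Otherwise
Lemma~\ref{lem:select}, with $N=\{0\}$, gives a limit $\psi(|\xi-\zeta|)$
with $\psi$ bounded, and hence with $E=0$. By Lemma~\ref{lem:ode}(iii),
there is $R$ such that $X<\eps_0$ and $Y>aX$ at $r=R$. For large $j$,
Lemma~\ref{lem:nobubble} applies with $x_0=x_j+r_j\zeta$ and $r_0=Rr_j$.
But $u$ is a solution in the whole ball $B_{r_0}(x_0)$, so the flux is
zero. This is a contradiction.

Thus every sequence $u_{r_j}$ is controlled off $\{0\}$. Let
$U=\psi(|\xi-\zeta|)$ be any nonzero limit; one exists by
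Lemma~\ref{lem:remove}. Write $P(u)$ for the constant value of $P(u,r)$.
Then $P(u)=P(U,1)=c_{n,k}|\Sn|E$. For $\zeta=0$ this is \eqref{eq:PE}. For
$\zeta\ne0$, $U$ is a smooth entire solution and both sides vanish.

Suppose $E=0$. By Lemma~\ref{lem:ode}(iii), as $|\xi|\to\infty$ we have
$|\xi|^aU\to0$ and $\Z U/|U|\to\eta-a>0$. Lemma~\ref{lem:nobubble}, with
$x_0=0$ and $r_0=Rr_j$ for large $R$ and $j$, then gives $P(u)<0$. This is
again a contradiction.

So all nonzero limits are Fowler solutions centered at $0$, with the same
energy $E_0<0$ and hence the same minimum $X_->0$ of $X$. If $0$ were also
a limit, continuity of $\phi$ would give $r_j\to0$ with
$\phi(r_j)=X_-/2$. No limit is compatible with this.
\end{proof}

\subsection{Convergence to a single Fowler solution}

The last step uses Jacobi fields, in the spirit of \cite{KMPS}.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
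Assume that the singularity is not removable, and fix $\gamma\in(0,1)$.

\step{Step 1: decay of the angular derivatives.}
For $i\ne l$, the function $w=x_i\partial_lu-x_l\partial_iu$ has mean zero
on spheres and solves the linearized equation
\begin{equation}\label{eq:linear}
\dv\bigl(T_{k-1}(D^2u)\nabla w\bigr)+p|u|^{p-1}w=0 .
\end{equation}
By Proposition~\ref{prop:fowler}, $m(t)=\max_{|x|=e^t}|x|^a|w|$ is bounded
for $t\le-1$. We claim that $m(t)=O(e^{\gamma t})$.

Suppose that $e^{-\gamma\tau_j}m(\tau_j)\to\infty$, and let $t_j$ maximize
$m(t)e^{-\gamma|t-\tau_j|}$ over $t\le-1$. Then $t_j\to-\infty$, and
$m(t)\le m(t_j)e^{\gamma|t-t_j|}$ for $t\le-1$. Along a subsequence,
$e^{at_j}w(e^{t_j}\xi)/m(t_j)$ converges to a nonzero solution $w_\infty$
of the equation linearized at a Fowler solution $\psi(|\xi|)$. It has mean
zero on spheres, and $|w_\infty|\le r^{-a}\max\{r^\gamma,r^{-\gamma}\}$,
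where $r=|\xi|$.

Let $T_r=\binom{n-1}{k-1}(\psi'/r)^{k-1}$ and $T_\theta>0$ be the radial
and tangential eigenvalues of the Newton tensor of $\psi(|\xi|)$. Consider
the coefficient of $w_\infty$ along a spherical harmonic with eigenvalue
$\lambda\ge n-1$, and write it as $\psi'(r)h(r)$. The translation field
$\psi'(r)\theta_1$ also solves the linearized equation. Hence
\[
(\varpi h')'=(\lambda-n+1)\,r^{n-3}\,T_\theta\,(\psi')^2\,h,\qquad
\varpi=r^{n-1}T_r(\psi')^2 .
\]
Here $\psi'$ is comparable to $r^{-a-1}$, and so $\varpi$ is comparable to
$r^{-1}$. The function $h_0=1+\int_0^r\varpi^{-1}$ is a positive
supersolution comparable to $1+r^2$. Since
$|h|\le C\max\{r^{1+\gamma},r^{1-\gamma}\}$, we have $h/h_0\to0$ at both
ends. The maximum principle gives $h\equiv0$. Therefore $w_\infty\equiv0$,
which is a contradiction.

\step{Step 2: the phase.}
Fix $\theta_0\in\Sn$ and let $\tilde u(x)=u(|x|\theta_0)$. By Step~1 and
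interior estimates for \eqref{eq:linear},
\[
|D^l(u-\tilde u)|\le C|x|^{-a-l+\gamma},\qquad l=0,1,2 .
\]
Hence the pair $(X,Y)$ associated with $\tilde u$ solves
\eqref{eq:system} up to errors $O(e^{\gamma t})$ as $t\to-\infty$. By
Proposition~\ref{prop:fowler}, it approaches the level set $\{E=E_0\}$.

If $E_0=E_\Lambda$, nondegeneracy of the minimum gives
$|\dot E|\le Ce^{\gamma t}(E-E_\Lambda)^{1/2}$. So
$(E-E_\Lambda)^{1/2}=O(e^{\gamma t})$, and $X=\Lambda+O(e^{\gamma t})$.

If $E_0>E_\Lambda$, choose smooth coordinates $(E,\vartheta)$ near the
closed orbit, with $\vartheta\in\mathbb R/\mathbb Z$, in which
\eqref{eq:system} reads $\dot E=0$, $\dot\vartheta=\omega(E)$. Our pair
satisfies $\dot E=O(e^{\gamma t})$ and
$\dot\vartheta=\omega(E)+O(e^{\gamma t})$. Integrating from $-\infty$
gives
\[
E=E_0+O(e^{\gamma t}),\qquad
\vartheta=\omega(E_0)t+\vartheta_0+O(e^{\gamma t}).
\]
The constant $\vartheta_0$ does not depend on $\gamma$, and it determines
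the required Fowler solution.
\end{proof}

\section{The upper endpoint}\label{sec:endpoint}

At $p=p^\sharp$ the exponent $\kappa$ vanishes. The Pohozaev identity for
translations then becomes an identity of Kazdan--Warner type \cite{KW} on
the sphere, and it removes the obstruction in a Lyapunov--Schmidt
reduction.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix $\alpha\in(0,1)$. For $\varphi\in C^{2,\alpha}(\Sn)$ close to
$\Lambda$, put $v=-r^{-a}\varphi(\theta)$ and
$\mathcal N(\varphi)=\D[v]\big|_{\Sn}$. Then $D^2v\in\Gamma_k$ and
$\mathcal N(\Lambda)=0$. By homogeneity, $v$ is a solution if and only if
$\mathcal N(\varphi)=0$.

For smooth $\varphi$, with $T=T_{k-1}(D^2v)$,
\[
\D[v]\,v_i=\dv\Bigl(
\frac{v_i\,T\nabla v-v\,T\nabla v_i+v\,\sigma_k(D^2v)\,e_i}{k+1}
+\frac{|v|^{p+1}}{p+1}\,e_i\Bigr).
\]
The vector field is homogeneous of degree $-a(p+1)=1-n-\kappa=1-n$. Its
flux through $\partial B_r$ is therefore independent of $r$, and
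integration over an annulus gives
\begin{equation}\label{eq:KW}
\int_{\Sn}\mathcal N(\varphi)\,v_i=0,\qquad i=1,\dots,n .
\end{equation}
By approximation, this holds for all $\varphi\in C^{2,\alpha}$ close to
$\Lambda$.

The linearization has the form
$\mathcal N'(\Lambda)=-T_\theta(\Delta_{\Sn}+\beta)$, with constants
$T_\theta>0$ and $\beta$. At $\varphi=\Lambda$ we have
$v_i=a\Lambda\theta_i$ on $\Sn$. Differentiating \eqref{eq:KW} there shows
that the range of $\mathcal N'(\Lambda)$ is orthogonal to every
$\theta_i$. Hence $\beta=n-1$, and the kernel and cokernel are both
spanned by $\theta_1,\dots,\theta_n$.

By the implicit function theorem, for small $\eps$ there are
$\mu_\eps\in\Rn$ and $\chi_\eps\in C^{2,\alpha}(\Sn)$, orthogonal to all
$\theta_i$ and tending to $0$ with $\eps$, such that
\[
\mathcal N(\Lambda+\eps\theta_1+\chi_\eps)=\mu_\eps\cdot\theta .
\]
Now \eqref{eq:KW} reads $\sum_l\mu_{\eps,l}\int_{\Sn}\theta_lv_i=0$ for
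all $i$. The matrix $\bigl(\int_{\Sn}\theta_lv_i\bigr)$ is close to a
positive multiple of the identity, so $\mu_\eps=0$. Thus
$\varphi=\Lambda+\eps\theta_1+\chi_\eps$ gives a solution. It is smooth by
elliptic regularity, and it is nonconstant for $\eps\ne0$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Av} P. Aviles, Local behavior of solutions of some elliptic
equations, \emph{Comm. Math. Phys.} 108 (1987), 177--192.

\bibitem{BV} M.-F. Bidaut-V\'eron and L. V\'eron, Nonlinear elliptic
equations on compact Riemannian manifolds and asymptotics of Emden
equations, \emph{Invent. Math.} 106 (1991), 489--539.

\bibitem{Br} F. Brock, Continuous rearrangement and symmetry of solutions
of elliptic problems, \emph{Proc. Indian Acad. Sci. Math. Sci.} 110
(2000), 157--204.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry
and local behavior of semilinear elliptic equations with critical Sobolev
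growth, \emph{Comm. Pure Appl. Math.} 42 (1989), 271--297.

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, The Dirichlet
problem for nonlinear second order elliptic equations, III,
\emph{Acta Math.} 155 (1985), 261--301.

\bibitem{CW} K.-S. Chou and X.-J. Wang, A variational theory of the
Hessian equation, \emph{Comm. Pure Appl. Math.} 54 (2001), 1029--1064.

\bibitem{DFGQ} W. Dai, J. Fu, C. Gui and G. Qin, Optimal rigidity results
for the $k$-Hessian equation of Lane--Emden type, arXiv:2608.04422.

\bibitem{GS} B. Gidas and J. Spruck, Global and local behavior of positive
solutions of nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.}
34 (1981), 525--598.

\bibitem{KW} J. Kazdan and F. Warner, Curvature functions for compact
2-manifolds, \emph{Ann. of Math.} 99 (1974), 14--47.

\bibitem{KMPS} N. Korevaar, R. Mazzeo, F. Pacard and R. Schoen, Refined
asymptotics for constant scalar curvature metrics with isolated
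singularities, \emph{Invent. Math.} 135 (1999), 233--272.

\bibitem{La} D. Labutin, Potential estimates for a class of fully
nonlinear elliptic equations, \emph{Duke Math. J.} 111 (2002), 1--49.

\bibitem{Li} P.-L. Lions, Isolated singularities in semilinear problems,
\emph{J. Differential Equations} 38 (1980), 441--450.

\bibitem{MZ} S. Ma and S. Zang, Isolated singularities of $k$-Hessian
equations, arXiv:2610.29079.

\bibitem{Mo} C. B. Morrey, On the analyticity of the solutions of analytic
non-linear elliptic systems of partial differential equations, I,
\emph{Amer. J. Math.} 80 (1958), 198--218.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, Singularity and
decay estimates in superlinear problems via Liouville-type theorems, I,
\emph{Duke Math. J.} 139 (2007), 555--579.

\bibitem{Sc} R. Schoen, On the number of constant scalar curvature metrics
in a conformal class, in \emph{Differential Geometry}, Longman, 1991,
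311--320.

\bibitem{Tr} N. Trudinger, Weak solutions of Hessian equations,
\emph{Comm. Partial Differential Equations} 22 (1997), 1251--1261.

\bibitem{TW1} N. Trudinger and X.-J. Wang, Hessian measures I,
\emph{Topol. Methods Nonlinear Anal.} 10 (1997), 225--239.

\bibitem{TW2} N. Trudinger and X.-J. Wang, Hessian measures II,
\emph{Ann. of Math.} 150 (1999), 579--604.

\bibitem{Ts} K. Tso, Remarks on critical exponents for Hessian operators,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990), 113--122.

\bibitem{WL} Y. Wang and Y. Lei, On critical exponents of a $k$-Hessian
equation in the whole space, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 149
(2019), 1555--1575.

\bibitem{XY} M. Xu and H. Yang, Isolated singularities of weak solutions
to the quasilinear Lane--Emden equation, arXiv:2611.30803.

\bibitem{Y} H. Yang, Asymptotic behavior of solutions to the critical
$p$-Laplace equation near isolated singularities, arXiv:2611.09440.

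\end{thebibliography}

\end{document}
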